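\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\w}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bF}{\overline{\mathcal F}}
\newcommand{\bX}{\overline X}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
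\DeclareMathOperator{\rk}{rk}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Potentially semi-stable deformation rings]{On potentially semi-stable deformation rings of $\mathrm{Gal}(\overline{\Q}_p/\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be odd. Outside two explicit situations, the framed potentially semi-stable deformation rings of a two dimensional mod $p$ representation of $\mathrm{Gal}(\overline{\Q}_p/\Qp)$ are shown to be Cohen--Macaulay, for all regular weights and all inertial types. For $p\ge5$ we determine exactly the residual representations for which all these rings are Cohen--Macaulay.
\end{abstract}
\maketitle

\section{Introduction}

Fix an odd prime $p$ and a large finite extension $L/\Qp$, with integers $\OO$, uniformizer $\varpi$ and residue field $k$. Let $\rho:G_{\Qp}\to\GL_2(k)$ be any continuous representation. Given Hodge--Tate weights $\w=(a,b)$ with $a<b$, an inertial type $\tau$ and a character $\psi$, Kisin \cite{Ki08} has defined a reduced $\OO$-flat quotient $R^{\square,\psi}_\rho(\w,\tau)$ of the framed deformation ring of $\rho$. Its points in characteristic zero are the potentially semi-stable lifts with weights $\w$, type $\tau$ and determinant $\psi\epsilon$, where $\epsilon$ is the cyclotomic character.

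Hu and Pa\v{s}k\={u}nas \cite[Thms.~1.1, 1.3]{HP} showed that this ring is Cohen--Macaulay under two hypotheses. First, $\tau$ is a sum of two distinct characters which extend to the Weil group. Second, either $\rho$ has scalar endomorphisms (with a restriction when $p=3$), or $\rho$ is split and generic and has no reducible lift of the given type. We allow every $\tau$ and every $\rho$, and find two obstructions.

\begin{thm}\label{main}
Let $p>2$. Suppose that neither of the following holds:
\begin{itemize}
\item[(A)] $\tau=\theta_1\oplus\theta_2$ for characters $\theta_1,\theta_2$ (possibly equal) which extend to $W_{\Qp}$, and $I_{\Qp}$ acts on $\rho$ by the scalar $\bar\theta_i\bar\epsilon^{\,a}$ for $i=1$ or $i=2$;
\item[(B)] $\tau$ is irreducible, and $\rho$ is absolutely irreducible with projective image $(\Z/2\Z)^2$.
\end{itemize}
Then $R^{\square,\psi}_\rho(\w,\tau)$ is either zero or Cohen--Macaulay.
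\end{thm}

For crystabelline types this includes split $\rho$ whose reducible locus is non-empty, the representations $\chi\oplus\chi\bar\epsilon$, ramified self-extensions of a character, and the case left out of \cite{HP} for $p=3$. Neither exception can be dropped.

\begin{thm}\label{sharp}
\begin{itemize}
\item[(i)] Let $p>2$. All the non-zero rings $R^{\square,\psi}_\rho(\w,\tau)$ with $\tau$ reducible are Cohen--Macaulay if and only if $\rho$ is not a twist of an unramified representation.
\item[(ii)] Let $p\ge5$. All the non-zero rings $R^{\square,\psi}_\rho(\w,\tau)$ are Cohen--Macaulay if and only if $\rho$ is neither a twist of an unramified representation nor absolutely irreducible with projective image $(\Z/2\Z)^2$.
\end{itemize}
\end{thm}

\begin{rem}
Unramified $\rho$ were already known to behave badly: see \cite{Sa} for crystalline lifts and \cite{LMM} for tame types in weight $(0,1)$. We do not decide for which pairs $(\w,\tau)$ in \textup{(A)} and \textup{(B)} the failure occurs. We also do not treat $p=2$, which \cite{HP} allows, or the crystalline quotient of $R^{\square,\psi}_\rho(\w,\tau)$ for scalar $\tau$.
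\end{rem}

The argument of \cite{HP} rests on the admissibility of completed principal series. Ours starts from an idea of Emerton, worked out by Bao \cite{Bao}: patching the coherent cohomology of modular curves, as in \cite{CG}, gives a module which the $q$-expansion principle shows to be cyclic over the deformation ring with the Hecke operator at $p$ adjoined. Bao deduces the Cohen--Macaulay property of crystalline rings in a bounded range of weights, where that operator is redundant.

We dispense with the operator at $p$ by changing the integral structure. The type $\tau$ defines a vector bundle on the generic fibre of the modular curve of level prime to $p$. We look for an integral model whose reduction has no $H^1$, and whose sections are detected by their Fourier coefficients of index prime to $p$. It is found by successive modifications along the special fibre, in the spirit of Langton \cite{La}. Forms of weight one obstruct the process, which explains (A). For irreducible $\tau$ we need a residue at a supersingular point to be non-zero, and this is where (B) is excluded.

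\subsection{Global application}
Let $F$ be a totally real field in which $p>2$ splits completely. Let $\bar\rho:G_{F,S}\to\GL_2(k)$ satisfy the standing hypotheses of \cite[\S8.3]{HP}, and let $\overline R^\psi_{F,S}$ be the global deformation ring of \cite[\S8.2]{HP}, with arbitrary regular weights and inertial types above $p$.

\begin{cor}\label{global}
Suppose that the local deformation rings defining $\overline R^\psi_{F,S}$ are non-zero, and that neither \textup{(A)} nor \textup{(B)} holds at any place above $p$. Then $\overline R^\psi_{F,S}$ is reduced, and free of finite positive rank over $\OO$.
\end{cor}

This follows from Theorem \ref{main}, Shotton's results \cite[\S5.5]{Sh} away from $p$, and \cite[Props.~8.3--8.5]{HP}. As explained in \cite[\S1.1]{HP}, it gives an integral $R=\mathbb T$ theorem.

\subsection{Organization}
The integral models are defined in \S\ref{prelim}, and a good one is selected in \S\ref{geom}. Theorem \ref{main} is proved in \S\ref{proof}. The counterexamples needed for Theorem \ref{sharp} are in \S\ref{further}.

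\section{Notation}

Let $K=\GL_2(\Zp)$, let $B=TN$ be its upper triangular subgroup, with $T$ diagonal and $N\cong\Zp$ unipotent, and let $I$ be the Iwahori subgroup. We put $G^p=\GL_2(\mathbb A^{p})$, where $\mathbb A^p$ denotes the finite adeles away from $p$. The quadratic character of $\Zp^\times$ is $\eta$, and $\epsilon$ has Hodge--Tate weight $1$. A bar denotes reduction modulo $\varpi$.

We enlarge $L$ whenever convenient. After a twist, $\w=(0,\kappa-1)$ with $\kappa\ge2$. Since $p>2$, the ring without fixed determinant is a power series ring in one variable over $R^{\square,\psi}_\rho(\w,\tau)$. So the choice of $\psi$, among those compatible with $(\rho,\w,\tau)$, is irrelevant.

\section{Preliminaries}\label{prelim}

\subsection{Types}\label{types}
Let $\sigma$ be the irreducible representation of $K$ attached to $\tau$ by Henniart \cite{He}, normalized so that a cusp form has inertial type $\tau$ at $p$ exactly when its local component contains $\sigma$. After a twist, the least $n\geq 1$ such that $\sigma$ factors through $\GL_2(\Z/p^n)$ is minimal among the twists of $\sigma$. Let $\sigma_m$ be the sum of the $N$-eigenspaces for characters of exact order $p^m$. There are four cases; see \cite{Ca,He}.

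\begin{itemize}
\item[(a)] $\tau$ is a sum of characters which do not extend to $W_{\Qp}$. Then $\sigma=\sigma_n$.
\item[(b)] $\tau$ is irreducible. Then $n\ge2$ and $\sigma=\sigma_n\oplus\sigma_{n-1}$.
\item[(c)] $\tau=\theta_1\oplus\theta_2$ with $\theta_1=\theta_2$. Then $n=1$ and $\sigma=\sigma_1\oplus\sigma_0$.
\item[(d)] $\tau=\theta_1\oplus\theta_2$ with distinct characters extending to $W_{\Qp}$. Then $\theta_1/\theta_2$ has conductor $p^n$.
\end{itemize}
In the first three cases the characters of $N$ occur with multiplicity one.

In case (d), $\sigma$ is induced from a character of the group of matrices which are upper triangular modulo $p^n$. So $\sigma=\bigoplus L_x$ is a sum of lines indexed by $x\in\mathbb P^1(\Z/p^n)$. The $B$-orbits are $O_0=\{[b:1]\}$ and $O_i=\{[1:c]:v_p(c)=i\}$ for $1\le i\le n$. Put $\sigma^{(i)}=\bigoplus_{x\in O_i}L_x$. Then $\sigma^{(0)}$ is the regular representation of $N/p^nN$. For $1\le i<n$, an element $b\in p^{n-i-1}N$ acts on $L_{[1:c]}\subset\sigma^{(i)}$ by $(\theta_1/\theta_2)^{\pm1}(1+bc)$. Hence, for $1\le i\le n$, the space $\sigma^{(i)}$ is the sum of the characters of order $p^{n-i}$, each taken once. Set
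\[\Sigma_1=(\sigma^{(0)})^{p^{n-1}N},\qquad \Sigma_2=\textstyle\bigoplus_{i\ge1}\sigma^{(i)}.\]
Both are $I$-stable, both are regular representations of $N/p^{n-1}N$, and $\sigma=\sigma_n\oplus\Sigma_1\oplus\Sigma_2$. Swapping $\theta_1$ and $\theta_2$ gives a second induced model of $\sigma$. In it $\Sigma_1$ and $\Sigma_2$ exchange roles, because the two $T$-eigenlines of $\sigma^N$ do so and $\Sigma_2$ is the $I$-span of $L_{[1:0]}$.

In every case we now have a $B$-stable decomposition
\[\sigma=\Sigma_0\oplus\dots\oplus\Sigma_r,\qquad\Sigma_0=\sigma_n,\]
with $r=0,1,1,2$ respectively. Choose $T$-eigenvectors $e_i$ generating $\Sigma_i$ over $N$. In case (d) we take for $e_0,e_1$ the projections of a basis vector of $L_{[0:1]}$, and for $e_2$ the analogue of $e_1$ in the second model.

\subsection{Equivariant sheaves}
For a small compact open subgroup $H\subset G^p$, let $X_H/\OO$ be the compactified modular curve of level $HK$, with special fibre $\bX_H$, Hodge bundle $\omega$ and divisor of cusps $C$. Then $\Omega\cong\omega^2(-C)$, and $\deg C/\deg\omega\to0$ as $H$ shrinks.

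An \emph{equivariant sheaf} is a family $\cG=(\cG_H)$ of coherent sheaves with an action of $G^p$ over the tower, such that $\cG_H$ is the sheaf of $H/H'$-invariants in the direct image of $\cG_{H'}$ for $H'$ normal in $H$. The transition maps are \'etale off the cusps and tame at the cusps. Therefore these sheaves form an abelian category, Hecke operators act on their cohomology, and the Serre dual $\cG^\dagger=\cG^\vee\otimes\Omega$ of an equivariant bundle is equivariant. Assertions about cohomology in which no level is named are meant for all levels.

For a non-zero equivariant bundle on $\bX$, the ratio $\deg\cG_H/(\rk\cG\cdot\deg\omega)$ can only increase as $H$ shrinks, and the same holds for $\cG^\dagger$. So it has a limit $\mu(\cG)$, from which it differs by at most $\deg C/\deg\omega$, and $\mu(\cG^\dagger)=2-\mu(\cG)$.

The group $G^p$ is transitive on connected components and on supersingular points, and ordinary Hecke orbits are infinite. Hence the supersingular locus is the only non-empty $G^p$-stable set of non-cuspidal closed points which is finite at each level.

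\subsection{Modular forms modulo $p$}\label{modp}
We refer to \cite{Ka,Ed} for the following. Let $\cM_j$ be the space of rational sections of $\omega^j$ on the tower $\bX$. Using the Hasse invariant, which has simple zeros at the supersingular points, we regard $\cM_j$ as depending only on $j$ modulo $p-1$, and write $\omega^s\subset\omega^{s+p-1}$. An equivariant line bundle in $\cM_j$ which agrees with $\omega^j$ at the cusps is $\omega^s$ for some $s\equiv j$, by the previous paragraph.

Let $\Fr$ be the $k$-linear Frobenius of $\bX$, and let $V=\Fr^*$, $U$ and $\vartheta=q\,d/dq$ be the usual operators. We have $U(f\,Vg)=g\,Uf$ and $\vartheta^{p-1}=1-VU$. On $\cM_2$, the space of rational differentials, $U$ is the Cartier operator, and $\vartheta:\cM_0\to\cM_2$ is the differential. Thus $U^i\omega^{2+p^it}\subset\omega^{2+t}$. Choosing $t\equiv s-2 \pmod{p-1}$ with $s\le2+p^it<s+p^i(p-1)$ gives
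\begin{equation}\label{pole}
V^iU^i\omega^s\subset\omega^{s+2p^i(p-1)}.
\end{equation}

Put $\cB_j=\ker(U|\cM_j)$. For $m\ge1$ the space $\Fr^m_*\cB_j$ has rank $(p-1)p^{m-1}$ over the rational functions, and $(f,g)\mapsto U^m(fg)$ identifies its Serre dual with $\Fr^m_*\cB_{2-j}$. Such identifications are equivariant up to a character of $G^p$. We often omit the index $j$.

\begin{lem}\label{irr}
The translates of any non-zero element span $\Fr^m_*\cB$ over the rational functions. In particular, an equivariant bundle with this generic fibre and a non-zero global section has degree $\ge0$ at all small levels.
\end{lem}
\begin{proof}
The leading exponent $\nu$ of a non-zero $q$-expansion of $f\in\cB$ is a $p$-adic unit. For every positive integer $u$ prime to $p$, some translate of $f$ has expansion proportional to $f(q^u)$. The exponents $u\nu$ fill up $(\Z/p^m)^\times$, whereas functions act through series in $q^{p^m}$. This gives $(p-1)p^{m-1}$ independent translates. For the last assertion, take their exterior product.
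\end{proof}

\subsection{Integral models}
Let $\pi:Y_H\to X_{H,L}$ be the cover of full level $p^n$, and put
\[\cV=\Hom_K(\sigma,\pi_*\omega^\kappa),\]
a bundle of rank $\dim\sigma$. Its Serre dual is a summand of $\pi_*(\omega^{2-\kappa}(-C))$, and $\pi^*\cV^\dagger$ embeds in a sum of $\dim\sigma$ copies of the negative line bundle $\omega^{2-\kappa}(-C)$. Hence, for $t\ge0$,
\begin{equation}\label{generic}
H^1(\cV\otimes\omega^t)=0,\qquad\deg\cV^\dagger<0,\qquad\chi(\cV)>\tfrac12\dim\sigma\cdot\deg\Omega .
\end{equation}

Assume $\mu_{p^n}\subset L$. The special fibre of the Katz--Mazur model of $Y_H$ is a reduced union of Igusa curves \cite[13.7.6]{KM}. Let $\mathrm{Ig}$ be the union of those on which the first vector of the Drinfeld basis $(P,Q)$ vanishes. It is stable under $B\times G^p$. Write $v(f)$ for the least order of vanishing of $f$ along its components, with $v(\varpi)=1$. This is the least valuation of a coefficient in the $q^{1/p^n}$-expansions of $f$ at the cusps on $\mathrm{Ig}$. For $\lambda\in\Z^r$ define a sheaf on $X$ by
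\[\cF(\lambda)=\{F\in\cV:\ v(F(e_i))\ge-\lambda_i\text{ for }0\le i\le r\},\qquad\lambda_0:=0.\]

The map $E\mapsto E/\langle Q\rangle$ identifies $\mathrm{Ig}/T$ with $\bX$ and, up to a diamond operator, the projection to $\bX$ with $\Fr^n$. So a rational section of $\omega^\kappa$ on $\mathrm{Ig}$ which is a $T$-eigenvector is an element of some $\Fr^n_*\cM_j$. On expansions this identification replaces $q^{1/p^n}$ by $q$. For $i\ge1$ the vector $e_i$ is fixed by $p^{n-1}N$, and we use $E/\langle pQ\rangle$ and $\Fr^{n-1}$ instead.

\begin{lem}\label{model}
$\cF(\lambda)$ is an equivariant vector bundle. Reducing the $\varpi^{\lambda_i}F(e_i)$ modulo $\varpi$ identifies the generic fibre of $\bF(\lambda)=\cF(\lambda)/\varpi$ with
\[\Fr^n_*\cB\oplus\Fr^{n-1}_*\cN,\]
where $\cN=0,\ \cB,\ \cM^1,\ \cM^1\oplus\cM^2$ in cases \textup{(a)--(d)}, each $\cM^i$ being some $\cM_j$. Off the supersingular locus, $\bF(\lambda)$ consists of the regular sections of this space.
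\end{lem}
\begin{proof}
Complete at a cusp, with parameter $z$. By \cite[10.9.1]{KM}, $\cV$ becomes $\Hom_N(\sigma,\OO[[z^{1/p^n}]][1/p])$. Evaluation at $e_i$ identifies the summand belonging to $\Sigma_i$ with the space of all series whose exponents lie in the classes modulo $\Z$ given by the characters of $\Sigma_i$. The conditions defining $\cF(\lambda)$ bound the coefficients of these series. They therefore define a lattice at each generic point of $\bX$, so $\cF(\lambda)$ is coherent and reflexive on a regular surface, hence locally free. The same description gives the generic fibre of $\bF(\lambda)$, and the last assertion at the cusps. The ordinary points where it fails form a finite Hecke-stable set, which is empty.
\end{proof}

The action of $G^p$ on each summand is the usual one twisted by a character, which twists Galois representations by a power of $\bar\epsilon$. In cases (c) and (d), the $N$-invariant line of $\Sigma_i$, for $i\geq 1$, becomes invariant under $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$ modulo $p^n$ once we twist by the inverse of one of $\theta_1,\theta_2$. So we may number the $\theta_i$ in such a way that the twist on $\cM^i$ is $\bar\theta_i$. If $\bar\theta_1=\bar\theta_2$ in case (d), then $n\ge2$ and $\cM^1=\cM^2$.

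Let $\one=(1,\dots,1)$ and put
\[\cK(\lambda)=\cF(\lambda+\one)/\cF(\lambda)\subset\Fr^{n-1}_*\cN .\]
By the definitions, $\cK(\lambda)$ is the intersection of $\bF(\lambda)$ with $\Fr^{n-1}_*\cN$, and $\cK(\lambda-\one)$ is the projection of $\bF(\lambda)$ to it. In particular $\cK(\lambda)\subset\cK(\lambda-\one)$.

\begin{lem}\label{bound}
Fix a small level and $t\ge0$. There is a function $\Phi_t$ on $\Z^r$ with
\begin{gather*}
\Phi_t(\lambda')-\Phi_t(\lambda)=\chi\bigl((\cF(\lambda')/\cF(\lambda))\otimes\omega^t\bigr)\quad\text{for }\lambda\le\lambda',\\
\Phi_t(\lambda)\le\chi(\cV\otimes\omega^t)\min(0,\lambda_1,\dots,\lambda_r)+O(1).
\end{gather*}
If $r>0$, then $\mu(\cK(\lambda+m\one))$ is $<0$ for $m\gg0$ and $>2$ for $m\ll0$.
\end{lem}
\begin{proof}
Let $\Phi_t(\lambda)$ be the length of the lattice $H^0(\cF(\lambda)\otimes\omega^t)$ relative to $H^0(\cF(0)\otimes\omega^t)$, minus the length of $H^1(\cF(\lambda)\otimes\omega^t)$, which is finite by \eqref{generic}. The first formula is the long exact sequence. Each $e_i$ generates $\sigma$ over $K$, so each $F\mapsto v(F(e_i))$ defines a norm on $H^0(\cV\otimes\omega^t)$. These norms are equivalent, which gives the inequality.

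The integers $\chi(\cK(\lambda+m\one)\otimes\omega^t)$ do not increase with $m$. By the inequality they are $\le0$ for $m\gg0$ and $\ge\chi(\cV\otimes\omega^t)$ for $m\ll0$. Apply Riemann--Roch, with $t=3$ in the first case. In the second take $t=0$, and use \eqref{generic} and $\dim\sigma\ge2\rk\cK$.
\end{proof}

\subsection{Globalization}\label{glob}
Until \S\ref{end} we assume that $\rho$ is semisimple and that $R:=R^{\square,\psi}_\rho(\w,\tau)$ is non-zero. As in \cite{Bao}, we realize $\rho$ by a CM form. Take an imaginary quadratic field $E$ in which $p$ is split if $\rho$ is reducible, and inert otherwise. By \cite[Lem.~4.1.1]{CHT} there is a character $\xi:G_E\to k^\times$ such that $\bar r=\Ind\xi$ restricts to $\rho$ at $p$, and such that $\xi$ is ramified at exactly one of the two places above some other split prime. Then $\bar r$ is odd, modular and dihedral, and is absolutely irreducible over $\Q(\zeta_p)$. A subscript $\m$ denotes localization at the corresponding maximal ideal of the unramified Hecke algebra.

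\section{Geometric input}\label{geom}

This section is devoted to the proof of the following statement.

\begin{prop}\label{good}
Suppose that \textup{(B)} does not hold. There are $\lambda\in\Z^r$ and $m\ge0$ with the following properties.
\begin{itemize}
\item[(i)] $H^1(\bF(\lambda))_\m=0$.
\item[(ii)] In cases \textup{(a)} and \textup{(b)}, $m=0$ and $H^0(\cK(\lambda))_\m=0$. In cases \textup{(c)} and \textup{(d)}, $\cK(\lambda+m\one)$ has an equivariant filtration with at most two graded pieces, each of the form $\Fr^{n-1}_*\omega^s$ with $s\le1$.
\item[(iii)] If $m>0$, then we are in case \textup{(d)} with $\bar\theta_1=\bar\theta_2$, and there is $j\in[2,p]$ such that
\[\cK(\lambda+i\one)=\cK(\lambda)\cong\Fr^{n-1}_*(\omega^j\oplus\omega^{j-p+1})\qquad(0\le i<m).\]
\end{itemize}
\end{prop}

\subsection{A vanishing lemma}

\begin{lem}\label{vanish}
Suppose that every equivariant quotient bundle of $\cK(\lambda)^\dagger$ has degree $\ge0$ at all small levels. Then $H^1(\bF(\lambda))\cong H^1(\cK(\lambda-\one))$.

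The hypothesis holds if $\cK(\lambda)$ is a successive extension of bundles $\Fr^{n-1}_*\omega^s$ with $s\le p^{n-1}$.
\end{lem}
\begin{proof}
Put $\cE=\bF(\lambda)^\dagger$, and let $\cE_1$ be the saturated equivariant subsheaf spanned by the global sections of all levels. At small levels $\deg\cE_1\ge0$, whereas $\deg\cE<0$ by \eqref{generic}.

Suppose that $\cE_1$ has non-zero projection to $(\Fr^n_*\cB)^\dagger$. This summand of the generic fibre is irreducible by Lemma \ref{irr}, and the irreducible constituents of $(\Fr^{n-1}_*\cN)^\dagger$ have smaller rank, namely at most $p^{n-1}$. So the generic fibre of $\cE_1$ contains $(\Fr^n_*\cB)^\dagger$. Then $\cE/\cE_1$ is a quotient of $\cK(\lambda)^\dagger$ and has degree $\ge0$, a contradiction. Thus all global sections of $\cE$ lie in $\cK(\lambda-\one)^\dagger$, and we conclude by duality.

On a curve of genus at least $2$, Frobenius direct image preserves semistability \cite{MP}. By Riemann--Roch, $\mu(\Fr^{n-1}_*\omega^s)=1+(s-1)/p^{n-1}$, which is $<2$ for $s\le p^{n-1}$. This gives the last assertion.
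\end{proof}

This proves Proposition \ref{good} in case (a), where $\cK=0$. In case (c) we have $\cK(\lambda)=\omega^{s(\lambda)}$, and Lemma \ref{bound} provides $\lambda$ with $s(\lambda)\le1<s(\lambda-1)$. Since $H^1(\omega^s)=0$ for $s\ge2$, this $\lambda$ works with $m=0$.

\subsection{Principal series types}
Assume that we are in case (d). The next proof uses the Frobenius periodicity argument of Lange and Stuhler \cite{LS}.

\begin{lem}\label{rank2}
Let $\cL\subset\cM^1\oplus\cM^2$ be an equivariant bundle which consists of the regular sections off the supersingular locus. There is an equivariant exact sequence
\[0\to\omega^s\to\cL\to\omega^{s'}\to0\qquad\text{with }s\ge s'.\]
If $\bar\theta_1\ne\bar\theta_2$, the subbundle is $\cL\cap\cM^1$ or $\cL\cap\cM^2$.
\end{lem}
\begin{proof}
On a geometric component of the tower, a rational form fixed by $\SL_2(\mathbb A^p)$ has constant $q$-expansion. So the $\SL_2(\mathbb A^p)$-stable lines in $\cM^1\oplus\cM^2$ are the two axes and, if the weights agree modulo $p-1$, the graphs of constants. The substitutions $q\mapsto q^u$ show that a line other than an axis can be $G^p$-stable only if $\bar\theta_1=\bar\theta_2$. The same description applies to $\Fr^{i*}\cL$, whose stable lines are therefore the pullbacks of those of $\cL$.

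If some $\Fr^{i*}\cL$ is unstable, its destabilizing line is unique, hence $G^p$-stable, and we are done. Otherwise write $\det\cL=\omega^w$. The bundles
\[\cL_i=\Fr^{i*}\cL\otimes\omega^{-w(p^i-1)/2}\]
are semistable of one and the same degree. At a fixed geometrically connected level there are finitely many such bundles over the finite field $k$, so $\cL_i\cong\cL_{i'}$ for some $i<i'$. A non-zero map between semistable bundles of equal slope vanishes nowhere. Thus, on a geometric component of the tower, $\Hom(\cL_i,\cL_{i'})$ is a smooth representation of $\SL_2(\mathbb A^p)$ of dimension at most $4$, and so is trivial. Our isomorphism therefore preserves stable lines.

The numbers $\mu(\cL')-\mu(\cL)$, for $\SL_2(\mathbb A^p)$-stable line subbundles $\cL'$, form a finite set $\Delta$. We have shown that $p^i\Delta=p^{i'}\Delta$. So $\Delta=\{0\}$, and either axis gives the required sequence.
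\end{proof}

For $n\ge2$ it is not evident that $\cK(\lambda)$ is the direct image of a bundle of rank two. We deduce this from the two induced models of $\sigma$.

\begin{lem}\label{wild}
Let $n\ge2$. Then $\cK(\lambda)=\Fr^{n-1}_*\cL$ with $\cL$ as in Lemma \ref{rank2}. If $\omega^{s_i}=\cL\cap\cM^i$, then the projection of $\cL$ to $\cM^i$ is $\omega^{s_i+l(p-1)}$, where $l\in\{0,1\}$ is independent of $i$.
\end{lem}
\begin{proof}
By Lemma \ref{model} we may work over the semilocal ring of $X_H$ at the supersingular points. Let $h$ belong to this ring. Each $x\in\mathbb P^1(\Z/p^n)$ determines a cyclic subgroup $C_x$ of order $p^{n-1}$ of the universal curve $E$ over $Y_H$, and hence an integral function $h_x=h(E/C_x)$. Define an endomorphism of $\cV$ by
\[(h*F)|_{L_x}=h_x\cdot F|_{L_x}.\]
The vectors $e_0,e_1$ are supported on points $x$ which all give the same $C_x$. So $h*$ multiplies $F(e_0)$ and $F(e_1)$ by $h_{[0:1]}$, which acts on $\cM^1$ as $\bar h$.

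We compute $(h*F)(e_2)$ at a cusp on $\mathrm{Ig}$. Let $i\ge1$ and $i'=\min(i,n-1)$. For $x\in O_i$, the Tate parameter of $E/C_x$ is $\zeta_xq^{p^{2i'-n+1}}$, where $\zeta_x$ is a $p$-power root of unity. Thus
\[h_x=\sum_\nu c_{i,\nu}\,\zeta_x^\nu\, q^{\nu p^{2i'-n+1}},\]
where $\sum c_{i,\nu}q^\nu$ is the expansion of a diamond translate $h_i$ of $h$, and $h_n=h_{n-1}$.

Let $Z$ be the operator on $\sigma^{(i)}$ which multiplies $L_x$ by $\zeta_x^\nu$. We claim that $Z$ permutes the $N$-eigencomponents of $e_2$ in $\sigma^{(i)}$, up to $p$-power roots of unity. This is clear for $i=n$. For $i<n$, note that $N$ acts as the inertia group of the cusp. So $x\mapsto\zeta_x$ is an $N$-eigenfunction whose character has order $p^{\max(0,n-1-2i)}<p^{n-i}$. Consequently $Z$ moves any given eigenline in the same way as some $t$ in the pro-$p$ subgroup of $T$. Now $t$ scales $e_2$ by a $p$-power root of unity, and $t^{-1}Z$ lies in a finite $p$-group of monomial matrices. The claim follows.

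The images under $F$ of the eigencomponents of $e_2$ have expansions with disjoint supports. By the claim, $h*$ preserves $\cF(\lambda)$, and on $\cM^2$ it multiplies the part coming from $\sigma^{(i)}$ by $V^{2i'}\bar h_i$. This part is the image of $V^{i-1}U^{i-1}-V^iU^i$ for $i<n$, and of $V^{n-1}U^{n-1}$ for $i=n$. So $h*$ acts on $\cM^2$ as
\begin{equation}\label{star}
V^2\bar h_1+\sum_{i=2}^{n-1}\bigl(V^{2i}\bar h_i-V^{2i-2}\bar h_{i-1}\bigr)\cdot V^{i-1}U^{i-1}.
\end{equation}

In particular $h*$ acts diagonally on $\cM^1\oplus\cM^2$ and preserves $\cK(\lambda)$. Hence the intersection of $\cK(\lambda)$ with $\cM^1$, and its projection to $\cM^1$, are stable under all $\bar h$. They are thus line bundles $\omega^{s_1}\subset\omega^{t_1}$. The second induced model gives likewise $\omega^{s_2}\subset\omega^{t_2}$ in $\cM^2$. (Replacing $e_0$ by another $T$-eigenvector of $\Sigma_0$ shifts $v(F(e_0))$ by a constant.) Moreover $\cK(\lambda)$ is the graph of an $h*$-equivariant isomorphism
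\[\omega^{t_1}/\omega^{s_1}\cong\omega^{t_2}/\omega^{s_2}.\]
Let $l$ be the length of these sheaves at a supersingular point, and let $\bar h$ have a simple zero at every such point. On the left, the cokernel of $h*$ has length $\min(l,1)$ per point. By \eqref{pole} and the inequality $p^{2i-2}-2p^{i-1}\ge2$ for $i\ge2$, the operator \eqref{star} raises the order along the supersingular locus by at least $2$. So on the right the cokernel has length at least $\min(l,2)$ per point. Hence $l\le1$. The quotients are then supported on the reduced supersingular locus, and it follows that $\cK(\lambda)$ is stable under multiplication by all $\bar h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good} in case \textup{(d)}]
For every $n\ge1$ we can now write $\cK(\lambda)=\Fr^{n-1}_*\cL(\lambda)$ and $\cL(\lambda)\cap\cM^i=\omega^{s_i(\lambda)}$. If $\delta_1,\delta_2$ is the standard basis of $\Z^2$, then
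\[\cF(\lambda+\delta_i)/\cF(\lambda)=\Fr^{n-1}_*\omega^{s_i(\lambda)},\]
and $\cL(\lambda-\one)$ projects onto $\omega^{s_i(\lambda-\delta_i)}\subset\cM^i$. At a small level put $\Psi(\lambda)=\Phi_0(\lambda)-\frac12(\lambda_1+\lambda_2)\deg C$. Then
\[\Psi(\lambda+\delta_i)-\Psi(\lambda)=(s_i(\lambda)-1)\deg\omega .\]
Since $\chi(\cV)>\deg C$, Lemma \ref{bound} shows that $\Psi(\lambda)\to-\infty$ as $|\lambda|\to\infty$. Let $\lambda$ be minimal, for the product order, among the points where $\Psi$ is largest. Then
\begin{equation}\label{max}
s_i(\lambda)\le1\quad\text{and}\quad s_i(\lambda-\delta_i)\ge2\qquad(i=1,2).
\end{equation}

Call $\cL$ \emph{positive} if it is an equivariant extension of two bundles $\omega^s$ with $s\ge2$, and \emph{negative} if it is one with $s\le1$. If $\bar\theta_1\ne\bar\theta_2$, then \eqref{max} and Lemma \ref{rank2} show that $\cL(\lambda)$ is negative and $\cL(\lambda-\one)$ is positive. Lemma \ref{vanish} finishes the proof, with $m=0$.

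Suppose $\bar\theta_1=\bar\theta_2$, so that $n\ge2$ and $\cM^1=\cM^2=\cM_j$ with $j\in[2,p]$. Call $\cL$ \emph{mixed} if $l=1$ and $s_1=s_2=j-p+1$. For a mixed bundle, the subbundle in Lemma \ref{rank2} must be $\omega^j$, and it splits one of the projections. So $\cL\cong\omega^j\oplus\omega^{j-p+1}$.

Consider the decreasing sequence $\cL(\lambda+i\one)$, $i\in\Z$. For $i\ge0$ both intersections with the axes have weight $\le1$. As $l\le1$, the bundle is negative or mixed. For $i<0$ both projections have weight $\ge2$, so the bundle is positive or mixed. The mixed terms are consecutive and equal. There are finitely many of them by Lemma \ref{bound}, because their direct images have $0<\mu<2$. Shift $\lambda$ along the diagonal to the first term which is not positive, and let $m$ be the number of mixed terms. Then (ii) and (iii) hold. Since $j\le p\le p^{n-1}$, Lemma \ref{vanish} gives (i).
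\end{proof}

\subsection{Irreducible types}
Assume that we are in case (b) and that (B) does not hold.

\begin{lem}\label{residue}
For each $\lambda$, one of $H^0(\cK(\lambda))_\m$ and $H^1(\cK(\lambda))_\m$ vanishes at all levels.
\end{lem}
\begin{proof}
Write $\cK=\cK(\lambda)\subset\Fr^{n-1}_*\cB$, and work over $\bar k$.

\emph{Step 1: $\cK$ is stable under $\vartheta^{(p-1)/2}$.} As $p$ is odd, $\tau\otimes\eta\cong\tau$. By uniqueness of types, there is an involution $\iota$ of $\sigma$ with $\iota g=\eta(\det g)g\iota$ for $g\in K$. It acts on the $N$-eigenlines of $\Sigma_i$ by signs, and raising the character to the power $u\in\Zp^\times$ multiplies the sign by $\eta(u)$. Compose $F\in\cV$ with $\iota$, and multiply by the locally constant function on $Y$ obtained from $\eta$ and the Weil pairing. This is an involution of $\cV$ which, up to sign, twists the expansion of each $F(e_i)$ by $\eta$. It preserves $\cF(\lambda)$, and the assertion follows.

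\emph{Step 2: an identity of residues.} Some twist of $\rho|_{I_{\Qp}}$ by a power of $\bar\epsilon$ is $1\oplus\bar\epsilon^{\,w-1}$ or $\omega_2^{w-1}\oplus\omega_2^{p(w-1)}$ with $1\le w\le(p+1)/2$, where $\omega_2$ is a fundamental character of level two. Indeed, in the irreducible case $w$ may be replaced by $p+3-w$, and $w=(p+3)/2$ is the situation (B). By \cite[Thm.~4.5]{Ed} and \cite{CV}, the corresponding twist of $\bar r$ comes from a normalized Katz cuspidal eigenform $\sum a_\nu q^\nu$ of weight $w$. Put $f_0=\sum_{(\nu,D)=1}a_\nu q^\nu$ for a sufficiently divisible $D$ prime to $p$, and let $\Pi\subset H^0(\omega^w)$ be the span of its translates.

Suppose that the lemma fails. Then $H^0(\cK)$ and $H^0(\cK^\dagger)$ contain eigenforms killed by $U$ whose Galois representations are twists of $\bar r$. Multiplying by locally constant functions, we may take the twists to be powers of $\bar\epsilon$. Move a non-zero coefficient to the exponent $1$. Then use unipotent and diagonal elements at the primes $\ell\mid D$ to turn the Kirillov function there into the characteristic function of $\prod\Z_\ell^\times$. This shows that $\vartheta^x\Pi\subset H^0(\cK)$ and $\vartheta^y\Pi\subset H^0(\cK^\dagger)$ for some $x,y\ge1$.

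Comparing weights gives $2w+2x+2y\equiv2\pmod{p-1}$. By Step 1 we may assume that
\[x+y\equiv e:=(p+1)/2-w\pmod{p-1}.\]
For $f,f'\in\Pi$ the differential $U^{n-1}(\vartheta^xf\cdot\vartheta^yf')$ is regular. The Cartier operator carries the residue at $s$ to the residue at $\Fr(s)$, and exact differentials have no residues. Integrating by parts, we get
\begin{equation}\label{res}
\Res_s\bigl(f\cdot\vartheta^{x+y}f'\bigr)=0\qquad(f,f'\in\Pi)
\end{equation}
at every supersingular point $s$ of the tower. There are no cusp forms of weight $w-p+1\le0$, so we can fix $s$ with $f_0(s)\ne0$. Endomorphisms of $E_s$ of degree prime to $p$ give elements of $G^p$ fixing $s$.

\emph{Step 3: the case $e\ge1$.} Here $\vartheta^{x+y}=\vartheta^e$. The operator $\vartheta:\omega^t\to\omega^{t+p+1}$ takes a generator at $s$ to a generator when $p\nmid t$ \cite{Ka}. So $\vartheta^ef_0$ generates $\omega^{w+e(p+1)}$ at $s$. Since
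\[2w+e(p+1)=2+(e+1)(p-1),\]
any $f\in\Pi$ of order exactly $e$ at $s$ makes $f\cdot\vartheta^ef_0$ a differential with a simple pole, contrary to \eqref{res}.

To find such an $f$, take $\gamma=1+\varphi$, where $\varphi\in\mathrm{End}(E_s)$ has degree divisible by $p$ exactly once. It acts on $H^1_{\mathrm{dR}}(E_s)$ by a non-trivial unipotent element fixing the Hodge line. Modulo the $p$-th power of the maximal ideal at $s$, the Gauss--Manin connection gives a horizontal basis $u,u'$ with $\gamma u=u$ and $\gamma u'=u'+u$. By Kodaira--Spencer, $\omega$ is spanned by $u+zu'$ for a local parameter $z$. As $\gamma$ preserves $\omega$, we find $\gamma z\equiv z/(1-z)$ and
\[\gamma\bigl(z^i(u+zu')^w\bigr)\equiv(1-z)^{-i-w}z^i(u+zu')^w\pmod{z^p}.\]
For $0\le i<e$ we have $0<i+w<p$, so $\gamma-1$ takes a section of order $i$ to one of order $i+1$. Thus $f=(\gamma-1)^ef_0$ will do.

\emph{Step 4: the case $e=0$.} Now $w=(p+1)/2\ge2$, so $U$ acts on $\Pi$ by the scalar $a_p$, and $\vartheta^{x+y}=1-VU$. By \eqref{res}, the differential $U(ff')-a_p^2ff'$ has no residue at $\Fr(s)$. That is,
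\[\Res_s(ff')=a_p^2\Res_{\Fr(s)}(ff').\]
The residue of a section of $\omega^{p+1}$ at a supersingular point is a non-zero multiple of its value there. Taking $f'=f_0$, we see that evaluation at $s$ and at $\Fr(s)$ are proportional non-zero functionals on $\Pi$. Choose an endomorphism of $E_s$ acting on $\omega_s$ by a generator $\zeta$ of $\mathbb F_{p^2}^\times$. It scales these functionals by $\zeta^w$ and $\zeta^{pw}$. Hence $p+1$ divides $w$, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good} in case \textup{(b)}]
Let $\lambda$ be the least integer such that $\mu(\cK(\lambda))<0$, or $H^1(\cK(\lambda))_\m\ne0$ at some level. It exists by Lemmas \ref{bound} and \ref{irr}. In both cases Lemmas \ref{irr} and \ref{residue} show that $\cK(\lambda)$ satisfies the hypothesis of Lemma \ref{vanish} and that $H^0(\cK(\lambda))_\m=0$. By minimality $H^1(\cK(\lambda-1))_\m=0$, so (i) holds.
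\end{proof}

\section{The main theorem}\label{proof}

Keep the assumptions of \S\ref{glob}, suppose that (B) does not hold, and take $\lambda,m$ from Proposition \ref{good}.

\subsection{The patched module}
We take for $\psi\epsilon$ the global lift of $\det\bar r$ which is the product of $\epsilon^{\kappa-1}$, the Dirichlet character $\det\tau$, and a Teichm\"uller character unramified at $p$. Let $S$ consist of $2$ and the primes $\ell\ne p$ where $\bar r$ ramifies, and let $D$ be a high power of their product. Let $H_0$ be the group of integral matrices whose bottom row $(c,d)$ has $c\equiv0$ modulo $D^2$ and $d$ of $p$-power order modulo $D$.

For a set $Q$ of $g$ Taylor--Wiles primes congruent to $1$ modulo $p^t$, let $H_{Q,t}\subset H_0$ be the usual level. Its curve is geometrically connected, and is an \'etale cover, with group $\Delta_t=(\Z/p^t)^g$, of the curve with Iwahori level at $Q$. At these levels $H^0(\cdot)'$ denotes the direct summand of $H^0(\cdot)_\m$ obtained by localizing at a chosen eigenvalue of $U_\ell$ for each $\ell\in Q$, and applying the idempotent $\prod_{\ell\in S}(1-V_\ell U_\ell)$. The latter deletes the coefficients of index not prime to $D$. Put
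\[M=\Hom_\OO\bigl(H^0(X_{H_{Q,t}},\cF(\lambda))',\OO\bigr).\]
By Proposition \ref{good}(i) and Hochschild--Serre, $M$ is free over $\OO[\Delta_t]$.

Let $R_Q$ classify the deformations of $\bar r$ with determinant $\psi\epsilon$ which are unramified outside $S\cup Q\cup\{p\}$ and factor through $R$ at $p$. As in \cite[\S3]{CG}, it acts on $M$ once the modular deformation is twisted by the inverse square root of the diamond character of $\Delta_t$. Its image contains the diamond operators and the Hecke operators of every index prime to $Dp$. Let $a_1\in M$ send $F$ to the coefficient of $q^{1/p^n}$ in $F(e_0)$ at the cusp $\infty$, and put $P=M/R_Qa_1$.

Patching the framed pairs $(M,a_1)$, as in \cite[\S2.2]{Ki09} and \cite[\S3]{CG}, gives a maximal Cohen--Macaulay module $M_\infty$ over a ring $R_\infty$, and an element $a_1\in M_\infty$. Here $R_\infty$ is a power series ring over the completed tensor product of $R$ with the reduced $\OO$-flat framed deformation rings of determinant $\psi\epsilon$ at $S\cup\{\infty\}$. It is reduced, equidimensional and faithfully flat over $R$.

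The module $M_\infty$ is faithful, by the argument of \cite[Prop.~8.5]{HP}. Indeed, since $\bar r$ is odd, dihedral and absolutely irreducible over $\Q(\zeta_p)$, it has a lift unramified outside $S\cup\{p\}$ on any prescribed components of the local rings \cite{EGPZ}. Under the same hypotheses every such lift is modular \cite{Ki09,Tu}. As $D$ is large, the lift gives a point in the support of $M_\infty$. Its local components are generic, so this is a regular point of $\Spec R_\infty$ \cite[\S1.2]{Al}. The support is a union of irreducible components, so it is everything.

Put $P_\infty=M_\infty/R_\infty a_1$. By construction $P_\infty/\varpi^i$ is an inverse limit of finite modules $(P/\varpi^i)\otimes_\OO\mathcal T$, for suitable levels $H_{Q,t}$ and finite free quotients $\mathcal T$ of the power series ring in the framing variables. Below, ideals of $R$ act on finite level modules after this extension of scalars. An ideal which kills the kernel or the image of
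\begin{equation}\label{mult}
\varpi^i:P/\varpi\longrightarrow P/\varpi^{i+1}
\end{equation}
at every level does the same for $P_\infty$.

\subsection{A criterion for Cohen--Macaulayness}
In cases (c) and (d), let $\fu_i\subset R$ be generated by $\varpi$ and the entries of $\rho^\square(g)-\theta_i(g)$ for $g\in I_{\Qp}$, where $\rho^\square$ is the universal lift. Put $\fu=\fu_1\fu_2$. In cases (a) and (b) put $\fu=R$.

\begin{prop}\label{crit}
$R$ is Cohen--Macaulay at every prime which contains $\varpi$ and does not contain $\fu$.
\end{prop}
\begin{proof}
For $F\in H^0(\cV)'$, the expansion of $F(e_0)$ in $q^{1/p^n}$ involves only indices prime to $Dp$. Up to units its coefficients are the values of $a_1$ on Hecke translates of $F$. Hence $a_1(R_QF)\subset\OO$ if and only if $v(F(e_0))\ge0$. Together with Proposition \ref{good}(i), this identifies the Pontryagin dual of $P/\varpi^i$ with
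\[H^0(\cG_i)',\qquad\cG_i=\cF(\lambda+i\one)/\cF(\lambda).\]
The dual of \eqref{mult} is induced by $\cG_{i+1}\to\cG_{i+1}/\cG_i=\cK(\lambda+i\one)\subset\cK(\lambda)$.

We have $H^0(\omega^s)_\m=0$ for $s\le0$. The Galois deformation over the Hecke algebra of Katz forms of weight one is unramified at $p$ \cite[Thm.~1.1]{CS}. So, for $\omega\subset\cM^i$, the ideal $\fu_i$ kills $H^0(\omega)_\m$ and, by duality, $H^1(\omega)_\m$. By Proposition \ref{good}(ii), $\fu^2$ kills the image of \eqref{mult} for $i=m$.

Let $\fq$ be a prime of $R_\infty$ containing $\varpi$ but not $\fu$. By Nakayama's lemma $\varpi^mP_{\infty,\fq}=0$. Since $M_\infty$ is faithful and $\OO$-flat, we get an exact sequence
\begin{equation}\label{ses}
0\to R_{\infty,\fq}\xrightarrow{a_1}M_{\infty,\fq}\to P_{\infty,\fq}\to0 .
\end{equation}
By faithful flatness it suffices to show that $R_{\infty,\fq}$ is Cohen--Macaulay. If $m=0$ this is now clear.

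Let $m>0$ and take $j$ from Proposition \ref{good}(iii). Then $P/\varpi=P_1\oplus P_2$, where $P_2$ is killed by $\fu$, and $P_1$ is dual to $H^0(\omega^j)'$ and so is free over $k[\Delta_t]$. Hence $(P_\infty/\varpi)_\fq$ is zero or maximal Cohen--Macaulay over $R_{\infty,\fq}/\varpi$.

We claim that for $i<m$ the patched map \eqref{mult} is injective at $\fq$. At finite level the dual of its kernel embeds in $H^1(\cG_i)_\m$. This has a filtration with $i$ graded pieces, all subquotients of $H^1(\omega^{j-p+1})_\m$. If $j=p$, the kernel is killed by $\fu^i$ and the claim follows.

If $j<p$, consider the special fibres of the crystalline deformation spaces with weights $(0,j-1)$ and $(j-p,0)$, both twisted by $\bar\theta_1$. Let $\mathfrak a$ and $\mathfrak b$ be the ideals which they induce in $R$. The modules $H^0(\omega^j)_\m$ and $H^1(\omega^{j-p+1})_\m$ lift to torsion-free modules in characteristic zero, whose eigensystems are crystalline of these weights. So $\mathfrak a$ kills $P_1$, and $\mathfrak b^i$ kills the kernel. By Fontaine--Laffaille theory each of the two special fibres is empty, or irreducible of dimension $\dim R/\varpi$. They are both non-empty only for split $\rho$, and then they are distinct, since their generic points are non-split extensions in opposite directions. So no minimal prime of $R_\infty/\varpi$ contains $\mathfrak a+\mathfrak b$. Thus $\mathfrak b$ lies in no associated prime of $(P_\infty/\varpi)_\fq$, which proves the claim.

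Consequently $P_{\infty,\fq}$ is a successive extension of $m$ copies of $(P_\infty/\varpi)_\fq$, and has depth at least $\dim R_{\infty,\fq}-1$. The depth lemma applied to \eqref{ses} finishes the proof.
\end{proof}

\subsection{Proof of the main theorem}\label{end}
Let $\rho$ be arbitrary. Let $\mathcal X$ be the special fibre of the Emerton--Gee stack of potentially semi-stable representations of type $(\w,\tau)$. It is an algebraic stack of finite type over $k$, closed in the stack of rank two \'etale $(\varphi,\Gamma)$-modules, and $(R^{\square,\psi}_\rho(\w,\tau)/\varpi)[[t]]$ is a versal ring at $\rho$ \cite[Prop.~4.8.10, Thm.~4.8.12]{EG}. The spectrum of a noetherian versal ring is flat over $\mathcal X$. So $R^{\square,\psi}_\rho(\w,\tau)$ is Cohen--Macaulay exactly when $\rho$ lies in the Cohen--Macaulay locus of $\mathcal X$, which is open.

\begin{proof}[Proof of Theorem \ref{main}]
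If $\rho$ is semisimple, then $\fu=R$ because (A) fails, and Proposition \ref{crit} applies to the maximal ideal. Otherwise write $\rho=\left(\begin{smallmatrix}\chi_1&c\\0&\chi_2\end{smallmatrix}\right)$ and assume that $\rho\in\mathcal X$. The family $\left(\begin{smallmatrix}\chi_1&zc\\0&\chi_2\end{smallmatrix}\right)$ over $k[z]$ is isomorphic to $\rho$ where $z\ne0$, so it factors through the closed substack $\mathcal X$. Completing at $z=0$ gives a homomorphism
\[R=R^{\square,\psi}_{\chi_1\oplus\chi_2}(\w,\tau)\longrightarrow k[[z]].\]
Its kernel $\mathfrak p$ maps to the point $\rho$ of $\mathcal X$, and does not contain $\fu$ because (A) fails for $\rho$. By Proposition \ref{crit}, $R/\varpi$ is Cohen--Macaulay at $\mathfrak p$. By flat descent, $\mathcal X$ is Cohen--Macaulay at $\rho$.
\end{proof}

\section{Further discussions}\label{further}

Theorem \ref{sharp} follows from Theorem \ref{main} and the two propositions below. In both, $\w=(0,1)$.

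\subsection{Unramified representations}
Let $\tilde\epsilon$ be the Teichm\"uller lift of $\bar\epsilon$. The following is a variant of known examples \cite{Sa,LMM}.

\begin{prop}
Let $p>2$, let $\rho$ be unramified and let $\tau=\tilde\epsilon^{-1}\oplus1$. For any compatible $\psi$, the ring $R^{\square,\psi}_\rho(\w,\tau)$ is non-zero and not Cohen--Macaulay.
\end{prop}
\begin{proof}
The points where $\mathcal X$ is not Cohen--Macaulay form a closed set, so we may assume that Frobenius has distinct eigenvalues on $\rho$. By \cite[\S6]{Sv}, irreducible lifts of this type have irreducible reduction. Hence every lift of $\rho$ is an extension of an unramified character by an unramified twist of $\chi=\epsilon\tilde\epsilon^{-1}$. In a basis diagonalizing a fixed lift of Frobenius, inertia acts by $\left(\begin{smallmatrix}\chi&*\\0&1\end{smallmatrix}\right)$ or by $\left(\begin{smallmatrix}1&0\\ *&\chi\end{smallmatrix}\right)$, and split lifts show that both occur. So the spectrum, which has dimension $5$, is a union of two proper closed subsets. Their intersection consists of unramified lifts in characteristic $p$, and has dimension at most $3$. By Hartshorne's connectedness theorem \cite[Thm.~18.12]{Ei}, the ring is not Cohen--Macaulay.
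\end{proof}

\subsection{Projective image $(\Z/2\Z)^2$}

\begin{prop}
Let $p\ge5$ and let $\rho$ be absolutely irreducible with projective image $(\Z/2\Z)^2$. Let $\tau$ be an irreducible type of conductor $p^3$ with $\overline{\epsilon\det\tau}=\det\rho|_{I_{\Qp}}$. For any compatible $\psi$, the ring $R^{\square,\psi}_\rho(\w,\tau)$ is non-zero and not Cohen--Macaulay.
\end{prop}

Such $\tau$ exist, since supercuspidal representations of conductor $p^3$ exist with any tame central character.

\begin{proof}
Let $A$ be the unframed deformation ring with determinant $\psi\epsilon$, and $R$ its quotient of type $(\w,\tau)$. It suffices to treat $R$. There are two Weil--Deligne representations with the given type and determinant. Let $J_+,J_-\subset A$ define the closures of the two loci, and put $R_\pm=A/J_\pm$, so that $R=A/(J_+\cap J_-)$.

Twisting by the unramified quadratic character gives an involution $\iota$ of $A$ which exchanges $J_+$ and $J_-$. Twisting by a suitable ramified quadratic character gives a commuting involution $\iota'$ which preserves both. The representation $\mathrm{ad}^0\rho$ is the sum of the three quadratic characters. As $p\ge5$, the ring $A$ is formally smooth of relative dimension $3$, and $\iota$ has eigenvalues $1,-1,-1$ on its tangent space.

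The Serre weights of $\rho$ are two twists of $\mathrm{Sym}^{(p-1)/2}$ differing by $\eta\circ\det$. Their cycles are smooth curves $Z_1,Z_2\subset\Spec A/\varpi$, which $\iota$ preserves and $\iota'$ exchanges. Their union $Z$ is a node, being the special fibre of a ring $\OO[[x,y]]/(xy-p)$ of tame principal series type \cite[\S6]{Sv}. So $\iota$ has the same eigenvalue on two distinct tangent lines, and this eigenvalue is $-1$. We can therefore choose coordinates in which
\[\iota(x,y,z)=(-x,-y,z),\qquad Z=V(\varpi,z,xy).\]
The type $\sigma$ is induced from a character of $\Zp^\times I_1$, where $I_1$ is the pro-$p$ Iwahori subgroup. Hence its reduction contains each of the two Serre weights twice. By the Breuil--M\'ezard formula \cite[Thm.~1.1]{Pa}, the cycle of $R/\varpi$ is $2Z_1+2Z_2$. Using $\iota$, we see that $R_\pm/\varpi$ both have cycle $Z_1+Z_2$.

Suppose that $R$ is Cohen--Macaulay. The normalization of $R_+$ has reduced special fibre, lying between $k[[x,y]]/(xy)$ and $k[[x]]\times k[[y]]$. If it were the latter, every component of $\Spec R$ would specialize to just one $Z_i$. Since $R[1/p]$ is regular \cite[Thm.~3.3.8]{Ki08}, the punctured spectrum of $R$ would be disconnected, which is impossible. So it is the former, and by Nakayama's lemma $R_+$ is normal with special fibre $Z$. Thus $J_+=(f_1,f_2)$ with $f_1\equiv z$ and $f_2\equiv xy$ modulo $\varpi$.

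Put $J=J_++J_-$. The exact sequence
\[0\to R\to R_+\times R_-\to A/J\to0\]
shows that $A/J$ has positive depth. So $JR_+$ is a divisorial ideal supported on $Z_1\cup Z_2$. Being $\iota'$-stable, it equals $\varpi^iR_+$ for some $i\ge1$. Therefore $J=(\varpi^i,f_1,f_2)$. Now
\[f_1-\iota f_1,\ f_2-\iota f_2\ \in\ J\cap\varpi A=\varpi J_++(\varpi^i),\]
so $J$ is generated by the $\iota$-invariant elements $\varpi^i$, $f_1+\iota f_1$ and $f_2+\iota f_2$. Hence $\iota$ acts trivially on $J/\m_AJ$, and $J_+$ and $J_-=\iota J_+$ have the same image there. Nakayama's lemma gives $J=J_+$, which is false because $\varpi^i\notin J_+$.
\end{proof}

\end{document}
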